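\documentclass[letterpaper,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Span}{span}

\title{Rational approximation of affine subspaces of matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

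\begin{document}

\begin{abstract}
Let some entries of an $m\times n$ matrix vary, and fix the others. We show that the divergence half of the Khintchine--Groshev theorem holds for every choice of the fixed entries if and only if the free entries cannot all be moved above the diagonal by permuting rows and columns. The positive statement extends to directions spanned by matrices of rank one, and its case $n=1$ is the conjecture of Ram\'irez, Simmons and S\"uess on affine subspaces. For regular approximating functions, we show that one free entry always suffices if and only if $m$ and $n$ are coprime.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and results}

A matrix $X$ in the space $M_{m,n}$ of real $m\times n$ matrices is a system of $m$ linear forms in $n$ variables, and Diophantine approximation asks how close these forms come to taking integer values at integer points. Given $\psi:\NN\to\RR^+$, we call $X$ \emph{$\psi$-approximable} if $\norm{Xq}<\psi(|q|)$ for infinitely many $q\in\ZZ^n\setminus\{0\}$. Here $|\cdot|$ is the sup-norm and $\norm{\cdot}$ is the corresponding distance to $\ZZ^m$. The case $n=1$ is simultaneous approximation in $\RR^m$. For nonincreasing $\psi$, the \emph{Khintchine--Groshev theorem} says that almost every matrix is $\psi$-approximable if
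\begin{equation}\label{div}
\sum_{q\in\NN}q^{n-1}\psi(q)^m=\infty,
\end{equation}
and almost none is otherwise.

This gives no information once some entries of $X$ are prescribed. The matrices with given values in a given set of positions form an \emph{affine coordinate subspace}. We say that an affine subspace of $M_{m,n}$ is of \emph{Khintchine type for divergence} if almost all of its points are $\psi$-approximable whenever $\psi$ is nonincreasing and satisfies \eqref{div}. The analogous convergence property is easily destroyed by rational entries, but one can hope that the divergence property requires no arithmetic hypothesis.

For $n=1$, Ram\'irez, Simmons and S\"uess \cite{RSS} proved that all affine coordinate subspaces of dimension at least two are of Khintchine type for divergence. They treated coordinate lines under a Diophantine condition, and conjectured that all affine subspaces have the property. General affine subspaces were handled by Alvey \cite{Alvey} under a multiplicative Diophantine condition, and then by Huang \cite{Huang} when the exponent of the parametrizing matrix is less than the ambient dimension. For $m=1$ there is a theorem of Beresnevich--Ganguly--Ghosh--Velani \cite{BGGV}, again under a Diophantine condition.

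\begin{remark*}
For nondegenerate manifolds the divergence property is known when $n=1$ \cite{Ber,BD} and when $m=1$ \cite{BBKM}. For $m,n\geq2$, much of the work on submanifolds concerns extremality and exponents \cite{KMW,BKM,ABRS}. Beresnevich--Bernik--Budarina \cite{BBB} prove a Khintchine type theorem for small linear forms whose rows lie on nondegenerate manifolds, and raise the problem for more general submanifolds of matrices.
\end{remark*}

For matrices, the answer turns out to depend on the position of the free entries. Let
\[
\cU=\Big\{X\in M_{m,n}: X_{ij}=0\text{ whenever }\frac im>\frac{j-1}n\Big\}.
\]
If a matrix is drawn as a rectangle of $mn$ cells, the free entries of $\cU$ are the cells whose interiors lie above the diagonal of the rectangle. Call a linear subspace $\cN\subseteq M_{m,n}$ \emph{triangular} if $A\cN A'\subseteq\cU$ for some invertible real matrices $A,A'$. For coordinate subspaces it is equivalent to require that $A,A'$ be permutation matrices (Lemma \ref{lem:chain}). Our main result is the following.

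\begin{theorem}\label{thm:main}
Let $\cN\subseteq M_{m,n}$ be a linear subspace spanned by matrices of rank one.
\begin{itemize}
\item[(i)] If $\cN$ is not triangular, then $X_0+\cN$ is of Khintchine type for divergence for every $X_0\in M_{m,n}$.
\item[(ii)] If $\cN$ is triangular and is spanned by rational matrices of rank one, then there exist $X_0$ and a nonincreasing $\psi$ satisfying \eqref{div} such that no point of $X_0+\cN$ is $\psi$-approximable.
\end{itemize}
\end{theorem}

For coordinate subspaces this is a necessary and sufficient condition. In particular, it gives the sharp form, for all $m$ and $n$, of the dimension hypothesis in \cite[Theorem 1]{RSS}.

\begin{corollary}\label{cor}
\leavevmode
\begin{itemize}
\item[(a)] Every affine coordinate subspace of $M_{m,n}$ of dimension greater than
\[
\tfrac12\big(mn-m-n+\gcd(m,n)\big)
\]
is of Khintchine type for divergence, and this bound is best possible.
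\item[(b)] Let $a,b\geq1$. The affine coordinate subspaces whose free entries form an $a\times b$ submatrix are all of Khintchine type for divergence if and only if $a/m+b/n>1$.
\item[(c)] Every affine subspace of $M_{m,n}$ of codimension less than $\max(m,n)$ is of Khintchine type for divergence.
\end{itemize}
\end{corollary}

The case $n=1$ of (c) is the conjecture of \cite{RSS}. By (b), its direct analogue is false whenever $m,n\geq2$, already for coordinate lines. However, the function in Theorem \ref{thm:main}(ii) is constant on very long intervals. Call $\psi$ \emph{regular} if $q^n\psi(q)^m$ is nonincreasing. For such functions the behavior of lines is governed by the arithmetic of $m$ and $n$.

\begin{theorem}\label{thm:lines}
\leavevmode
\begin{itemize}
\item[(i)] If $\gcd(m,n)>1$, then there are an affine coordinate line in $M_{m,n}$ and a regular $\psi$ satisfying \eqref{div} such that no point of the line is $\psi$-approximable.
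\item[(ii)] If $\gcd(m,n)=1$, then for every $X_0\in M_{m,n}$, every $E$ of rank one, and every regular $\psi$ satisfying \eqref{div}, almost every point of $X_0+\RR E$ is $\psi$-approximable.
\end{itemize}
\end{theorem}

For instance, however five entries of a $2\times3$ matrix are fixed, almost no value of the sixth makes the matrix badly approximable.

\begin{remark*}
By Fubini's theorem, the positive statements pass to every affine subspace whose direction contains one of the directions above. We do not classify the remaining directions, such as those containing no matrix of rank one. For regular functions, our results classify the coordinate directions when $\gcd(m,n)$ is $1$ or $\min(m,n)$ (see Section \ref{sec:bad}), but not in intermediate cases such as $4\times6$.
\end{remark*}

\section{Proof of Theorem \ref{thm:main}(i): Nontriangular directions}\label{sec:main}

Suppose that a set $G$ of positive measure consists of points that are not $\psi$-approximable. Lattice points in suitable convex bodies then produce holes in $G$, and we show, by induction on the rank of the group that they generate, that the densities of these holes have a finite sum. In full rank this contradicts \eqref{div}. The counting of lattice points descends from \cite{RSS}. The use of the polynomial dependence of sublattices on parameters comes from Kleinbock--Margulis \cite{KM}, and submodularity was used to study manifolds of matrices in \cite{ABRS}.

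Fix a basis $q\mapsto b_k(q)a_k$ of $\cN$, indexed by $k\in[K]=\{1,\dots,K\}$, where $a_k\in\RR^m$, $|a_k|=1$, and $b_k$ is a linear form on $\RR^n$ of operator norm one. Put $d=m+n$ and write $\lambda$ for Lebesgue measure on $\RR^K$. Implied constants in this section depend only on $m$, $n$ and this basis.

We first restate triangularity. For $J\subseteq[K]$ let
\[
\alpha(J)=\dim\Span\{a_k:k\in J\},\qquad \beta(J)=\dim\bigcap_{k\notin J}\ker b_k.
\]
Both functions are nondecreasing, $\alpha$ is submodular, and $\beta$ is supermodular. Write $J\to J'$ if $J'\subseteq J$ and $m\beta(J')\geq n\alpha(J)$. Call $J$ \emph{reachable} if there is a chain $[K]=J_0\to\dots\to J_L=J$ with $L\geq0$.

\begin{lemma}\label{lem:chain}
The space $\cN$ is triangular if and only if $\emptyset$ is reachable. In that case $A,A'$ can be taken integral and unimodular if the basis is rational, and can be taken to be permutation matrices if the basis consists of matrix units.
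\end{lemma}

\begin{proof}
Given a chain ending at $\emptyset$, put $Y_l=\Span\{a_k:k\in J_l\}$ and $F_l=\bigcap_{k\notin J_l}\ker b_k$. These are decreasing sequences of subspaces with $F_0=\RR^n$, $Y_L=0$ and $\cN F_l\subseteq Y_l$. Choose bases of $\RR^m$ and $\RR^n$ in which each $Y_l$ and $F_l$ is spanned by an initial segment. In the two special cases these can be $\ZZ$-bases, respectively reorderings of the standard bases. Let $l$ be the largest index such that $F_l$ contains the $j$th basis vector. If $l=L$, then the $j$th column vanishes on $\cN$. Otherwise $j>\dim F_{l+1}$, and that column is supported on the rows $i\leq\dim Y_l\leq m(j-1)/n$.

Conversely, since $\alpha$ and $\beta$ do not depend on coordinates, suppose that $\cN\subseteq\cU$. Let $I_j$ be the set of $k$ for which $b_k$ involves one of the first $j$ variables. Then $n\alpha(I_j)\leq m(j-1)\leq m\beta(I_{j-1})$, so $[K]=I_n\to\dots\to I_0=\emptyset$.
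\end{proof}

For the rest of the section $\cN$ is not triangular. Let $\cG$ be the family of subsets of $[K]$ that contain a reachable set. Thus $[K]\in\cG$ and $\emptyset\notin\cG$.

\begin{lemma}\label{lem:family}
If $J'\subseteq J$, $J\in\cG$ and $J'\notin\cG$, then $m\beta(J')\leq n\alpha(J)-1$.
\end{lemma}

\begin{proof}
Take a chain $[K]=J_0\to\dots\to J_L\subseteq J$, and let $J^*$ maximize $f=m\beta-n\alpha$ among the sets between $J_L$ and $J$. By sub- and supermodularity and the monotonicity of $\beta$,
\[
m\beta(J_{l+1}\cup J^*)-n\alpha(J_l\cup J^*)\geq m\beta(J_{l+1})-n\alpha(J_l)+f(J^*)-f(J_l\cap J^*)\geq0.
\]
So $J^*$ is reachable. If we had $m\beta(J')\geq n\alpha(J)$, then
\[
m\beta(J'\cap J^*)\geq m\beta(J')+m\beta(J^*)-m\beta(J)\geq m\beta(J^*)-f(J)\geq n\alpha(J^*).
\]
Then $J'\cap J^*$ would be reachable, contrary to $J'\notin\cG$.
\end{proof}

Write points of $\RR^d$ as $z=(x,q)\in\RR^m\times\RR^n$, and put $b_k(z)=b_k(q)$. For $y\in\RR^K$ define
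\[
E_kz=(b_k(q)a_k,0),\qquad u_y=I+\sum_ky_kE_k,\qquad\Lambda=\{(X_0q-p,q):p\in\ZZ^m,\ q\in\ZZ^n\}.
\]
Then $u_yu_{y'}=u_{y+y'}$, and $u_y\Lambda$ is the unimodular lattice attached in the same way to the point of $X_0+\cN$ with coordinates $y$. Set
\[
\eta=\frac1{2n},\qquad\kappa=4K^2+1,\qquad C_1=2\kappa(K+1).
\]

\begin{lemma}\label{lem:scales}
Suppose that $X_0+\cN$ is not of Khintchine type for divergence, and put $\psi_t=2^{-t}/C_1$. Then there are a compact set $G\subseteq\RR^K$ of positive measure, a set $\cT\subseteq\NN$, and a nondecreasing sequence $(Q_t)_{t\in\cT}$ of positive numbers such that $\sum_{t\in\cT}\psi_t^mQ_t^n=\infty$,
\begin{equation}\label{growth}
Q_t/Q_r\leq2^{(m+\eta)(t-r)/n}\qquad(r,t\in\cT,\ r\leq t),
\end{equation}
and, with $B_t=[-\psi_t,\psi_t]^m\times[-Q_t,Q_t]^n$,
\begin{equation}\label{empty}
u_y\Lambda\cap C_1B_t=\{0\}\qquad(y\in G,\ t\in\cT).
\end{equation}
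\end{lemma}

\begin{proof}
Let $\psi$ witness the failure. By Dirichlet's theorem $\psi(q)\to0$. For large $t$ let $q_t=\max\{q:\psi(q)>2^{-t}\}$, so that $\sum2^{-mt}q_t^n=\infty$ by \eqref{div}. Put $Q_t=\min(q_t,2^{mt/n})/C_1$. The numbers $\eps_t=\psi_t^mQ_t^n$ are bounded and have infinite sum. Let $\cT$ be the set of $r$ such that $\eps_t\leq2^{\eta(t-r)}\eps_r$ for all $t\geq r$. This gives \eqref{growth}. For any $r$, an index $t\geq r$ maximizing $2^{-\eta t}\eps_t$ belongs to $\cT$ and satisfies $\eps_r\leq2^{-\eta(t-r)}\eps_t$. Hence the sum over $\cT$ still diverges.

A nonzero point of $u_y\Lambda\cap C_1B_t$ gives $q\neq0$ with $\norm{Xq}\leq2^{-t}<\psi(|q|)$, where $X$ is the matrix with coordinates $y$. If this happens for infinitely many $t$, then $X$ is $\psi$-approximable. So \eqref{empty} holds on a compact set of positive measure once finitely many elements are removed from $\cT$.
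\end{proof}

We fix these data and aim for a contradiction. In the rest of this section $r,s,t$ denote elements of $\cT$. A \emph{body} is a compact convex set that is symmetric about $0$. We use the following standard facts, in which $\Gamma$ is a discrete subgroup of $\RR^d$, $W$ is its span, and $B$ is a body. See \cite[Chapter 3]{TV} for the first two and \cite{RS} for the third.
\begin{itemize}
\item[\textbf{(C)}] A union of $M$ translates of $B$ contains $\ll M\,\#(\Gamma\cap B)$ points of $\Gamma$. If $R'\subseteq R$ are bodies with the same span, then $R$ is covered by $\ll\vol R/\vol R'$ translates of $R'$.
\item[\textbf{(V)}] We have $\#(\Gamma\cap B)\gg\vol_W(W\cap B)/\covol\Gamma$. The reverse inequality holds if $\Gamma\cap B$ spans $W$.
\item[\textbf{(S)}] If $W\subseteq\Span B$ and $\pi$ is the orthogonal projection with kernel $W$, then $\vol B\asymp\vol(W\cap B)\vol(\pi B)$, each volume being taken in the span of the body concerned.
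\end{itemize}

For $\delta>0$ and $V\in[0,\infty)^K$ put
\begin{align*}
Z(V)&=\sum_k[-V_k,V_k]a_k,& P_t(V)&=\{q\in\RR^n:|q|\leq Q_t,\ |b_k(q)|\leq V_k\ \forall k\},\\
R_t(\delta,V)&=[-\psi_t,\psi_t]^m+\delta Z(V),& B_t(\delta,V)&=R_t(\delta,V)\times P_t(V).
\end{align*}
These bodies are designed so that
\begin{equation}\label{shear}
u_yB_t(\delta,V)\subseteq(1+|y|/\delta)B_t(\delta,V).
\end{equation}
Let $\cD=\cD(y,\delta)\subseteq\RR^K$ be the closed cube with center $y$ and radius $\delta$, and let $s(\cD)$ be the least $t$ with $\psi_t/Q_t\leq\delta$. For a subgroup $\Gamma\subseteq\Lambda$ define the \emph{density}
\[
D_t(\cD,\Gamma,V)=\frac{\psi_t^m\;\#\big(u_y\Gamma\cap B_t(\delta,V)\big)}{\vol R_t(\delta,V)}.
\]
With $t,\cD,\Gamma$ understood, define $V^+\leq V$ by
\[
V_k^+=\max\{|b_k(z)|:z\in u_y\Gamma\cap B_t(\delta,V)\}.
\]
Finally, call $V$ \emph{$r$-admissible} if $\{k:V_k\geq Q_r\}\in\cG$.

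\begin{lemma}\label{lem:density}
Let $\cD=\cD(y,\delta)$ and $s=s(\cD)$.
\begin{itemize}
\item[(a)] If $\cD'\subseteq\cD$ is a cube, then $D_t(\cD,\Gamma,V)\ll D_t(\cD',\Gamma,V)$.
\item[(b)] If $\cD$ meets $G$, then $D_t(\cD,\Gamma,V)\ll1$.
\item[(c)] Let $s\leq r\leq t$. If $V$ is $s$-admissible and $V^+$ (formed at time $t$) is not $r$-admissible, then $D_t(\cD,\Gamma,V)\ll2^{-\eta(t-r)}D_r(\cD,\Gamma,V)$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), move to the center of $\cD'$ using \eqref{shear} and apply \textbf{(C)}. For (b), move to a point of $G\cap\cD$, cover $2B_t(\delta,V)$ by $\ll\psi_t^{-m}\vol R_t(\delta,V)$ translates of $B_t$, and apply \eqref{empty}.

For (c), let $J=\{k:V_k\geq Q_s\}$ and $J'=\{k:V_k^+\geq Q_r\}\subseteq J$. The $q$-components of the points of $u_y\Gamma\cap B_t(\delta,V)$ lie within $O(Q_r)$ of $\bigcap_{k\notin J'}\ker b_k$. They are therefore covered by $\ll(Q_t/Q_r)^{\beta(J')}$ cubes of side $Q_r$. Two points lying over the same cube differ by an element of $2B_r(\delta,V)$, so
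\[
\#\big(u_y\Gamma\cap B_t(\delta,V)\big)\ll(Q_t/Q_r)^{\beta(J')}\,\#\big(u_y\Gamma\cap B_r(\delta,V)\big).
\]
For $k\in J$ we have $\delta V_k\geq\delta Q_s\geq\psi_s\geq\psi_r$. Hence $[-\psi_r,\psi_r]^m$ is covered by $\ll(\psi_r/\psi_t)^{m-\alpha(J)}$ translates of $R_t(\delta,V)$, and so
\[
\vol R_r(\delta,V)\ll(\psi_r/\psi_t)^{m-\alpha(J)}\vol R_t(\delta,V).
\]
It follows that $D_t\ll(Q_t/Q_r)^{\beta(J')}2^{-(t-r)\alpha(J)}D_r$. Now use \eqref{growth}, noting that Lemma \ref{lem:family} gives $(m+\eta)\beta(J')/n-\alpha(J)\leq\eta-1/n=-\eta$.
\end{proof}

The next lemma measures the hole made by one lattice point.

\begin{lemma}\label{lem:slab}
Let $\rho>0$, and suppose that $V_k\leq|b_k(q)|\leq\kappa V_k$ for all $k$. Then for all $x\in\RR^m$,
\[
\lambda\Big\{y:|y|\leq2\kappa\rho,\ \Big|x+\sum_ky_kb_k(q)a_k\Big|\leq2\kappa\psi_t\Big\}\ll\frac{\rho^K\psi_t^m}{\vol R_t(\rho,V)}.
\]
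The reverse inequality holds if $x\in\kappa R_t(\rho,V)$.
\end{lemma}

\begin{proof}
Let $\nu_c(x)$ be the left side with $c$ in place of $2\kappa$. The body $R=R_t(\rho,(|b_k(q)|)_k)$ lies between $R_t(\rho,V)$ and $\kappa R_t(\rho,V)$. We have $\nu_c(0)=c^K\nu_1(0)$. Translating by one solution shows that $\nu_c(x)\leq\nu_{2c}(0)$ for all $x$, and that $\nu_{2c}(x)\geq\nu_c(0)$ for $x\in cR$. Moreover $\nu_c$ vanishes outside $cR$ and has integral $(2c\rho)^K(2c\psi_t)^m$. Integrating $\nu_1$ and $\nu_2$ gives $\nu_1(0)\asymp\rho^K\psi_t^m/\vol R$, and both claims follow.
\end{proof}

To stop the holes from concentrating on a small set, we will move to a parameter at which the span of $\Gamma$ is nearly invariant.

\begin{lemma}\label{lem:invariant}
There are a finite set $\Theta\subseteq\cD(0,1/2)$ and a constant $C_2\geq1$ with the following property. For every cube $\cD(y_0,\delta)$ and every subspace $W\subseteq\RR^d$ there is $y\in y_0+\delta\Theta$ such that
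\begin{equation}\label{inv}
\delta E_k(u_yW\cap B)\subseteq u_yW+C_2B
\end{equation}
for all $k$ and all bodies of the form $B=B_t(\rho,V)$.
\end{lemma}

\begin{proof}
Each facet of $R_t(\rho,V)$ is parallel to a hyperplane spanned by some of the $a_k$ and the standard basis vectors. So there is a fixed finite spanning set $\Xi$ of linear forms on $\RR^d$ such that every $B$ in question has the form $\{z:|\xi(z)|\leq h_\xi\ \forall\xi\in\Xi\}$. We prove \eqref{inv} for all sets of this form. By compactness it suffices to consider $h_\xi>0$, and we may assume $W\neq0$.

Let $w_1,\dots,w_j$ be a basis of $W$. For $I=(\xi_1,\dots,\xi_j)\in\Xi^j$ put $f_I(y)=\det(\xi_i(u_yw_l))_{i,l}$. The product $f$ of those $f_I$ that are not identically zero is a polynomial of bounded degree. Hence, for a suitable fixed grid $\Theta$,
\[
\max_{y_0+\delta\Theta}|f|\gg\sup|f|\gg\prod_{f_I\not\equiv0}\sup|f_I|,
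\]
the suprema being over $\cD(y_0,\delta)$. (Both inequalities follow by rescaling and compactness.) At a point $y$ attaining the maximum we have $|f_I(y)|\gg\sup|f_I|$ for all $I$, and therefore $|\partial_kf_I(y)|\ll\delta^{-1}|f_I(y)|$.

Given $B$, choose $I$ maximizing $|f_I(y)|/\prod_{\xi\in I}h_\xi$. For $\zeta\in\Xi$, $w\in W$ and $y'$ near $y$, Cramer's rule gives
\[
\zeta(u_{y'}w)=\sum_{\xi\in I}c_{\zeta\xi}(y')\,\xi(u_{y'}w),
\]
where $c_{\zeta\xi}=f_{I'}/f_I$ and $I'$ is $I$ with $\xi$ replaced by $\zeta$. Thus $|\partial_kc_{\zeta\xi}(y)|\ll\delta^{-1}h_\zeta/h_\xi$. Suppose that $z=u_yw\in B$, and let $z'\in u_yW$ be the point with $\xi(z')=\xi(E_kz)$ for all $\xi\in I$. Differentiating the last display and using $E_kw=E_kz$, we get
\[
|\zeta(E_kz-z')|=\Big|\sum_{\xi\in I}\partial_kc_{\zeta\xi}(y)\,\xi(z)\Big|\ll\delta^{-1}h_\zeta.\qedhere
\]
\end{proof}

We come to the main estimate. For $t\geq s(\cD)$, let $S_t^j(\cD)$ be the supremum of $D_t(\cD,\Gamma,V)$ over all subgroups $\Gamma\subseteq\Lambda$ of rank at most $j$ and all $s(\cD)$-admissible $V$.

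\begin{lemma}\label{lem:main}
For each $0\leq j\leq d$ there is $\theta_j\in(0,1)$ such that every cube $\cD$ with $\lambda(\cD\setminus G)\leq\theta_j\lambda(\cD)$ satisfies
\[
\sum_{t\geq s(\cD)}S_t^j(\cD)\ll1.
\]
\end{lemma}

\begin{proof}
If $\Gamma=0$ then $V^+=0$. So the case $j=0$ follows from Lemma \ref{lem:density}(b),(c) with $r=s(\cD)$ and $\theta_0=1/2$. Let $j\geq1$ and assume the result for $j-1$. The constants below do not depend on $\theta_j$, which will be chosen small.

\emph{Step 1: Passing to a subcube.} Write $\cD=\cD(y_0,\delta)$ and put
\[
\rho=\frac{\delta}{2K(2\kappa+1)C_2}.
\]
Take $\theta_j$ so small that the complement of $G$ has proportion less than $\theta_{j-1}$ in every cube of radius $\rho$ inside $\cD$. For $y\in y_0+\delta\Theta$ let $\cD_y=\cD(y,\rho)$, and note that $\cD(y,(2\kappa+1)\rho)\subseteq\cD$. Put $s=s(\cD_y)$, which does not depend on $y$. For $t\geq s$, let $e_t(y)$ be the supremum of $D_t(\cD_y,\Gamma,V)$ over all $s$-admissible $V$ and all $\Gamma$ of rank at most $j$ whose span satisfies \eqref{inv} at $y$. Then $0<e_t(y)\ll1$.

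There are $O(1)$ indices with $s(\cD)\leq t<s$, and each has $S_t^j(\cD)\ll1$. For $t\geq s$ we have
\[
S_t^j(\cD)\ll2^{-\eta(t-s)}+\sum_{y\in y_0+\delta\Theta}e_t(y).
\]
Indeed, if $V$ is $s$-admissible we use Lemmas \ref{lem:invariant} and \ref{lem:density}(a). If it is not, then neither is $V^+$, and we use Lemma \ref{lem:density}(b),(c) on $\cD$ with $r=s$. So it suffices to fix $y$ and bound the sum of the numbers $e_t=e_t(y)$.

Call $t\geq s$ a \emph{peak} if $e_r\leq2^{\eta(t-r)/2}e_t$ whenever $s\leq r\leq t$. For any $t\geq s$, an index $r\in[s,t]$ maximizing $2^{\eta r/2}e_r$ is a peak and satisfies $e_t\leq2^{-\eta(t-r)/2}e_r$. It therefore suffices to bound the sum over the peaks $t\geq s+C_3$, where $C_3$ is a large constant. Fix such a peak $t$.

\emph{Step 2: Arranging that $V=V^+$.} Choose $\Gamma$ and $V^0$ as in the definition of $e_t$, with density at least $e_t/2$. Define $V^{l+1}=(V^l)^+$ and $\cK^l=u_y\Gamma\cap B_t(\rho,V^l)$. By induction on $l$,
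\[
\cK^l=u_y\Gamma\cap\big(R_t(\rho,V^l)\times P_t(V^0)\big).
\]
One application of \textbf{(C)} therefore gives $D_t(\cD_y,\Gamma,V^l)\gg e_t$, uniformly in $l$.

Suppose that $V^l$ is $s$-admissible, and let $s\leq r\leq t-C_3$. If $V^{l+1}$ were not $r$-admissible, Lemma \ref{lem:density}(c) would give
\[
e_t\ll2^{-\eta(t-r)}e_r\leq2^{-\eta C_3/2}e_t,
\]
which is false for large $C_3$. So $V^{l+1}$ is $r$-admissible for all such $r$, including $r=s$, and the argument can be repeated. The finite sets $\cK^l$ decrease, so they stabilize. We obtain $V$ such that
\begin{equation}\label{saturated}
V=V^+,\qquad D_t(\cD_y,\Gamma,V)\asymp e_t,\qquad V\text{ is $r$-admissible for }s\leq r\leq t-C_3.
\end{equation}
Write $B=B_t(\rho,V)$ and $\cK=u_y\Gamma\cap B$, and choose $z_k\in\cK$ with $|b_k(z_k)|=V_k$.

\emph{Step 3: Making holes.} Consider $z_0=\sum_kn_kz_k$ with $n_k\in\{0,\dots,4K\}$. When the other coefficients are fixed, at most four values of $n_k$ give $|b_k(z_0)|<2V_k$. So some choice has $|b_k(z_0)|\geq2V_k$ for all $k$. Every $z\in z_0+\cK$ then lies in $\kappa B$ and satisfies $V_k\leq|b_k(z)|\leq\kappa V_k$. In particular $z\neq0$, since $V\neq0$.

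For such $z$, let $H_z$ be the set of $y'\in\cD(y,2\kappa\rho)$ for which the $x$-component of $u_{y'-y}z$ has norm at most $2\kappa\psi_t$. Lemma \ref{lem:slab} gives
\begin{equation}\label{lower}
\sum_{z\in z_0+\cK}\lambda(H_z)\gg\rho^Ke_t.
\end{equation}
If $y''$ is within $2\psi_t/Q_t$ of $H_z$, then $u_{y''-y}z\in C_1B_t$. By \eqref{empty},
\begin{equation}\label{far}
\operatorname{dist}(H_z,G)>2\psi_t/Q_t.
\end{equation}

\emph{Step 4: Covering the holes.} By continuity, each point of $\cD(y,2\kappa\rho)\setminus G$ is the center of a cube of radius less than $\rho$ in which the complement of $G$ has proportion exactly $\theta_{j-1}$. The Besicovitch covering theorem provides countably many of these cubes, say $\cD_i=\cD(y_i,\rho_i)$, that cover $\cD(y,2\kappa\rho)\setminus G$ with bounded overlap. They do not depend on $t$, and since they lie in $\cD$,
\begin{equation}\label{small}
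\sum_i\lambda(\cD_i)\ll\lambda(\cD\setminus G)\ll\theta_j\rho^K.
\end{equation}
Put $s_i=s(\cD_i)\geq s$. Suppose that $H_z$ meets $\cD_i$. As $\cD_i$ also meets $G$, \eqref{far} shows that $t\geq s_i$. Moreover $u_{y_i-y}z\in2\kappa B'$, where $B'=B_t(\rho_i,V)$. Applying \textbf{(C)}, and Lemma \ref{lem:slab} centered at $y_i$, we get
\begin{equation}\label{upper}
\sum_{z\in z_0+\cK}\lambda(H_z\cap\cD_i)\ll\lambda(\cD_i)\,D_t(\cD_i,\Gamma,V).
\end{equation}
We claim that for $t\geq s_i$,
\begin{equation}\label{cases}
D_t(\cD_i,\Gamma,V)\ll\mathbf 1_{\{t<s_i+C_3\}}+S_t^{j-1}(\cD_i)+e_t.
\end{equation}
For $t<s_i+C_3$ this follows from Lemma \ref{lem:density}(b). Otherwise $V$ is $s_i$-admissible by \eqref{saturated}. Let $W'$ be the span of $u_{y_i}\Gamma$. If $u_{y_i}\Gamma\cap B'$ does not span $W'$, then it generates a group of rank less than $j$, and the density is at most $S_t^{j-1}(\cD_i)$.

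Suppose that it does span $W'$. Apply \eqref{inv} to each $z_k$, add the results, and then apply $u_{y_i-y}$. By \eqref{shear} and the choice of $\rho$, this gives
\[
\rho Z(V)\times\{0\}\subseteq W'+\tfrac12B.
\]
Since $B\subseteq B'+(\rho Z(V)\times\{0\})$, the orthogonal projection $\pi$ with kernel $W'$ satisfies $\pi B\subseteq\pi B'+\frac12\pi B$, whence $\pi B\subseteq2\pi B'$. The bodies $B$ and $B'$ have the same span, which contains $W'$. So \textbf{(V)} and \textbf{(S)} give
\[
\frac{\#(u_{y_i}\Gamma\cap B')}{\#(u_{y_i}\Gamma\cap B)}\ll\frac{\vol(W'\cap B')}{\vol(W'\cap B)}\ll\frac{\vol B'}{\vol B}=\frac{\vol R_t(\rho_i,V)}{\vol R_t(\rho,V)}.
\]
Also $\#(u_{y_i}\Gamma\cap B)\ll\#\cK$ by \eqref{shear} and \textbf{(C)}. Thus $D_t(\cD_i,\Gamma,V)\ll e_t$, and \eqref{cases} is proved.

Combining \eqref{lower}--\eqref{cases}, we find that
\[
\rho^Ke_t\ll\theta_j\rho^Ke_t+\sum_{i:\,s_i\leq t}\lambda(\cD_i)\big(\mathbf 1_{\{t<s_i+C_3\}}+S_t^{j-1}(\cD_i)\big).
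\]
For small $\theta_j$ the first term on the right is absorbed by the left side. Now sum over the peaks $t\geq s+C_3$. The induction hypothesis applies to each $\cD_i$, so by \eqref{small} the total is $\ll\rho^K$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
If the statement fails, Lemma \ref{lem:scales} applies. By Lebesgue's density theorem, some cube $\cD$ has $\lambda(\cD\setminus G)\leq\theta_d\lambda(\cD)$. For $t\geq s(\cD)$ the vector $V=(Q_t,\dots,Q_t)$ is $s(\cD)$-admissible, and \textbf{(V)} gives
\[
S_t^d(\cD)\geq D_t(\cD,\Lambda,V)\gg\psi_t^mQ_t^n.
\]
These numbers have infinite sum, contradicting Lemma \ref{lem:main}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}(ii): Triangular directions}

We first construct base points that work at a single scale. Partition $\{1,\dots,mn\}$ in two ways, into the intervals $I_i=((i-1)n,in]$ for $i\leq m$ and into the intervals $J_j=((j-1)m,jm]$ for $j\leq n$. The entry $(i,j)$ is free in $\cU$ exactly when all of $I_i$ precedes $J_j$. Let $\mathcal V$ be the space of matrices supported on the entries with $I_i\cap J_j\neq\emptyset$.

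\begin{lemma}\label{lem:primes}
For large $N$, every point of $\mathcal V$ is within $O(1/N)$ of some $X\in\mathcal V$ such that
\[
\norm{(X+Y)q}\geq(2N)^{-n}\qquad(Y\in\cU,\ q\in\ZZ^n,\ 0<|q|<N^m).
\]
\end{lemma}

\begin{proof}
Choose distinct primes $p_1,\dots,p_{mn}\in[N,2N]$. The matrices with entries
\[
X_{ij}=\sum_{l\in I_i\cap J_j}\frac{c_l}{p_l},\qquad c_l\in\ZZ,\quad p_l\nmid c_l,
\]
are $O(1/N)$-dense in $\mathcal V$. Define $j(l)$ by $l\in J_{j(l)}$, and let $0<|q|<N^m$. If $q_j$ is divisible by $p_l$ for all $l\in J_j$, then $q_j=0$. So there is a largest $l$ with $p_l\nmid q_{j(l)}$, say $l\in I_i$, and $q_j=0$ whenever $I_i$ precedes $J_j$. Hence $(Yq)_i=0$. On the other hand, $(Xq)_i=\sum_{l'\in I_i}c_{l'}q_{j(l')}/p_{l'}$ is not an integer, and its denominator is at most $(2N)^n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
The inequality of Lemma \ref{lem:primes}, with its right side halved, persists on a neighborhood of $X$, uniformly in $Y$. A nested sequence of closed balls in $\mathcal V$ therefore yields one matrix $X_1$ for which the halved inequality holds along a sequence $(N_l)$ with $N_{l+1}\geq2N_l$.

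By Lemma \ref{lem:chain} there are integral unimodular $A,A'$ with $A\cN A'\subseteq\cU$. Define $X_0$ by $AX_0A'=X_1$. Then for some $c>0$,
\[
\norm{Xq}\geq cN_l^{-n}\qquad(X\in X_0+\cN,\ l\geq1,\ 0<|q|\leq cN_l^m).
\]
Put $\psi(q)=cN_l^{-n}$, where $l$ is least with $q\leq cN_l^m$. No point of $X_0+\cN$ is $\psi$-approximable, and each large $l$ contributes $\gg c^{m+n}$ to the series \eqref{div}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
There are $m+n-\gcd(m,n)$ pairs $(i,j)$ with $I_i\cap J_j\neq\emptyset$. By symmetry, half of the other pairs are free entries of $\cU$. So the number in (a) is $\dim\cU$, and (a) follows.

Let $\cN$ be the direction in (b). For any invertible $A,A'$, some matrix in $A\cN A'$ has a nonzero entry with $i\geq a$ and $j\leq n-b+1$. So triangularity forces $a/m\leq(n-b)/n$. Conversely, if this inequality holds, the submatrix fits in the upper right corner of $\cU$.

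For (c), suppose that the codimension is less than $m$. For each $j$, the direction of the subspace contains a nonzero matrix supported on the $j$th column. These $n$ matrices have no common kernel, whereas the first column vanishes on $\cU$. Their span is therefore not triangular, and we apply Theorem \ref{thm:main}(i) and Fubini's theorem. If the codimension is less than $n$, argue with rows, noting that the last row vanishes on $\cU$.
\end{proof}

\section{Proof of Theorem \ref{thm:lines}(i): Dimensions with a common factor}\label{sec:bad}

We use the classical fact that badly approximable matrices of every shape exist \cite[Chapter II]{Schmidt}.

\begin{proof}[Proof of Theorem \ref{thm:lines}(i)]
Let $g=\gcd(m,n)>1$. Choose $Y\in M_{m/g,n/g}$ and $c>0$ with $\norm{Yq}\geq c|q|^{-n/m}$ for all integer $q\neq0$. Let $X$ be any block upper triangular matrix whose $g$ diagonal blocks all equal $Y$. Considering the last nonzero block of $q\in\ZZ^n\setminus\{0\}$, we see that $\norm{Xq}\geq c|q|^{-n/m}$. The entries above the diagonal blocks are arbitrary, and $\psi(q)=cq^{-n/m}$ is regular and satisfies \eqref{div}.
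\end{proof}

When $g=\min(m,n)$, these matrices form a translate of $\cU$. In that case the function in Theorem \ref{thm:main}(ii) can therefore be taken regular.

\section{Proof of Theorem \ref{thm:lines}(ii): Coprime dimensions}

The example above comes from a proper sublattice whose covolume stays bounded above and below under the diagonal flow. We show that for coprime $m,n$ such behavior is confined to a sparse set of times, and that at the other times the holes are well spread out. In this section implied constants depend only on $m$ and $n$.

Suppose that the statement fails, and define $\Lambda$, $u_y$, $a$, $b$ as in Section \ref{sec:main}, with $K=1$. The function $\omega(q)=\min(1,q^n\psi(q)^m)$ is nonincreasing, and $\sum\omega(q)/q=\infty$. Let $C\geq10$ be a large constant. For $T$ a power of two and $t$ an integer in the \emph{block} $[T,2T)$, put
\[
\eps_t=(4C)^{-d}\omega(2^{2mT}),\qquad g_t=\eps_t^{-1/d}\operatorname{diag}(2^{nt}I_m,2^{-mt}I_n),\qquad\Delta_{y,t}=g_tu_y\Lambda.
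\]
The lattice $\Delta_{y,t}$ has covolume $1/\eps_t$, and with $h_t=2^{-dt}$ we have $\Delta_{y+sh_t,t}=u_s\Delta_{y,t}$ for $s\in\RR$. Two applications of the condensation test give $\sum\eps_t=\infty$. This remains true if we keep only the blocks with $T$ large and $\eps_t\geq T^{-2}$, as we do from now on.

A nonzero point of $\Delta_{y,t}$ of norm at most $2C$ gives $q\neq0$ with $\norm{Xq}<\min(\psi(|q|),2^{-nt})$. So there is a set $G\subseteq\RR$ of positive measure on which no such point exists, for all large $t$. After permuting rows and changing signs, the first coordinate of $a$ is $1$. The substitution that subtracts $x_1$ times the $i$th coordinate of $a$ from $x_i$, for each $i\geq2$, is unimodular, commutes with $g_t$, and changes norms by a factor of at most two. We may thus assume that $a=(1,0,\dots,0)$ and
\begin{equation}\label{empty2}
\Delta_{y,t}\cap[-C,C]^d=\{0\}\qquad(y\in G).
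\end{equation}
Write $z=(z_1,z')\in\RR\times\RR^{d-1}$, so that $u_sz=(z_1+sb(z),z')$. Put
\[
\Pi(L)=\{z:|z_1|\leq L,\ |z'|\leq1\},\qquad N_{y,t}(L)=\#\big(\Delta_{y,t}\cap\Pi(L)\big).
\]

Fix $y\in G$, a block $[T,2T)$, and real numbers $1\leq h\leq k\leq T$. For a subgroup $\Gamma\subseteq\Lambda$ let
\[
\phi_\Gamma(t)=k+\log_2\covol\big(\operatorname{diag}(2^{-k},1,\dots,1)\,g_tu_y\Gamma\big).
\]
Thus $\phi_{\{0\}}=k$ and $\phi_\Lambda=\log_2(1/\eps_t)$. Call $t$ \emph{$(k,h)$-bad} for $y$ if $\phi_\Gamma(t)\leq h$ for some primitive $\Gamma\neq\Lambda$.

\begin{lemma}\label{lem:sparse}
The block contains $\ll T(h/k)^{1/(d+1)}$ times that are $(k,h)$-bad for $y$.
\end{lemma}

\begin{proof}
By \eqref{empty2} and Minkowski's theorem, $\phi_\Gamma(t)\geq\log_2\covol(g_tu_y\Gamma)\geq0$, provided $C$ is large. The standard inequality $\covol(\Gamma\cap\Gamma')\covol(\Gamma+\Gamma')\leq\covol\Gamma\covol\Gamma'$ then gives $\phi_{\Gamma\cap\Gamma'}\leq\phi_\Gamma+\phi_{\Gamma'}$.

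Within the block, increasing $t$ by one multiplies each Pl\"ucker coordinate by a factor $2^{in-jm}$, where $0\leq i\leq m$, $0\leq j\leq n$, and $i+j$ is the rank. So $\phi_\Gamma$ is $mn$-Lipschitz. If the rank is neither $0$ nor $d$, then coprimality gives $in-jm\neq0$. Hence the largest coordinate at any given time at least doubles with each step in one of the two directions. Applying this midway between $t$ and $t'$, where $\phi_\Gamma\geq0$, we find for such $\Gamma$ and $H\geq1$ that
\begin{equation}\label{short}
\phi_\Gamma(t),\phi_\Gamma(t')\leq H\quad\Longrightarrow\quad|t-t'|\ll H.
\end{equation}

Let $M=(k/h)^{1/(d+1)}$, which we may assume is at least $4mn$. For $0\leq i\leq d$ put $H_i=hM^i<k$, and let $r_i(t)$ be the least rank of a primitive $\Gamma$ with $\phi_\Gamma(t)\leq H_i$. If $t$ is bad, then $d>r_0(t)\geq\dots\geq r_d(t)\geq1$. Assign to $t$ an index $i$ with $r_i(t)=r_{i+1}(t)$, and a group $\Gamma_t$ attaining $r_i(t)$.

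Suppose that $t,t'$ have the same index $i$ and that $|t-t'|\leq H_{i+1}/(2mn)$. At both times,
\[
\phi_{\Gamma_t\cap\Gamma_{t'}}\leq2H_i+H_{i+1}/2\leq H_{i+1}.
\]
By minimality of the ranks and primitivity, $\Gamma_t=\Gamma_t\cap\Gamma_{t'}=\Gamma_{t'}$. So $|t-t'|\ll H_i$ by \eqref{short}. Each index therefore accounts for $\ll TH_i/H_{i+1}=T/M$ times.
\end{proof}

Call $t$ \emph{good} for $y$ if it is not $(k,h)$-bad for any of the pairs
\[
(2^i,2i)\quad(i_0\leq i\leq\log_2T),\qquad(T^{1/4},T^{1/8}),\qquad(T^{1/2},T^{1/3}).
\]
By Lemma \ref{lem:sparse}, we can fix $i_0$ so that at least half of every large block is good for $y$. Let $G_t$ be the Borel set of $y\in G$ for which $t$ is good, and put $L_1=2^{T^{1/4}}$ and $L_2=2^{T^{1/2}}$.

\begin{lemma}\label{lem:good}
Let $y\in G_t$. Then
\begin{equation}\label{spread}
N_{y,t}(\ell)\ll\ell\big(\eps_t+(\log2\ell)^{-2}\big)\qquad(\ell\geq1).
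\end{equation}
Moreover, $\Delta_{y,t}\cap\Pi(L_1)$ contains a point with $|b(z)|\geq1/4$, and $\Delta_{y,t}\cap L_1^{-2}\Pi(L_2)$ spans $\RR^d$.
\end{lemma}

\begin{proof}
Let $k=2^i$ with $i_0\leq i\leq\log_2T$. Applying \textbf{(V)} in the span of the points being counted gives
\[
2^{-k}N_{y,t}(2^k)\ll\max_\Gamma2^{-\phi_\Gamma(t)}\leq\eps_t+k^{-2}.
\]
By \textbf{(C)} we have $N_{y,t}(\ell)/\ell\ll N_{y,t}(L)/L$ for $L\leq\ell$. Since $N_{y,t}(1)=1$ and $T^{-2}\leq\eps_t$, this proves \eqref{spread}.

For either of the last two pairs $(k,h)$, let $\Gamma$ be the primitive group determined by the first $d-1$ successive minima with respect to $\Pi(2^k)$. Minkowski's second theorem bounds the last minimum by $\ll2^{\phi_\Lambda(t)-\phi_\Gamma(t)}\leq T^22^{-h}$. For $\Pi(L_2)$ this is $o(L_1^{-2})$. For $\Pi(L_1)$ it is $o(1)$, and hence so is the covering radius. A lattice point close to a point $(0,q)$ with $|q|=b(q)=1/2$ then has the required property.
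\end{proof}

\begin{lemma}\label{lem:holes}
For each $y\in G_t$ there are $\sigma\in[2L_1^{-2},2]$, $\rho\in[1,L_1^2]$ and a finite union of intervals $H\subseteq[-\rho,\rho]$ such that:
\begin{itemize}
\item[(a)] for each $s\in H$ there is $z\in\Delta_{y,t}$ with $|z_1+sb(z)|\leq1$, $|z'|\leq3$ and $\sigma/2\leq|b(z)|\leq2\sigma$;
\item[(b)] $\lambda(H)\gg\eps_t\rho$;
\item[(c)] $\lambda(H\cap J)\ll\sigma^{-1}N_{y,t}(\ell)$ for every interval $J$ of length $\ell\geq1$.
\end{itemize}
\end{lemma}

\begin{proof}
Among the points $v\in\Delta_{y,t}$ with $|v'|\leq2$ and $b(v)\neq0$, choose one minimizing $v_1^2/|b(v)|$. Put $U=|v_1|$, $\sigma=|b(v)|$ and $\rho=2U/\sigma$. We have $U\geq10$ by \eqref{empty2}, and $U^2/\sigma\leq4L_1^2$ by Lemma \ref{lem:good}. The bounds on $\sigma$ and $\rho$ follow. By minimality,
\begin{equation}\label{minimal}
|b(w)|\leq\sigma w_1^2/U^2\qquad(w\in\Delta_{y,t},\ |w'|\leq2).
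\end{equation}
Let $H$ be the union of the intervals $\{s:|z_1+sb(z)|\leq1\}$ over all $z\in v+(\Delta_{y,t}\cap\Pi(U/20))$. For these $z$, \eqref{minimal} gives $|b(z)-b(v)|\leq\sigma/400$. So (a) holds, and the intervals lie in $[-\rho,\rho]$ and have length $\asymp1/\sigma$.

If $w$ is the difference of two distinct such points, then $|w'|\leq2$ and $10\leq|w_1|\leq U/10$. By \eqref{minimal},
\[
|w_1+sb(w)|\geq\tfrac45|w_1|\geq8\qquad(|s|\leq\rho).
\]
Thus the intervals are disjoint. There are $\gg\eps_tU$ of them by \textbf{(V)}, which gives (b). If two of them meet $J$, then the same inequality at a point of $J\cap[-\rho,\rho]$ gives $|w_1|\ll\ell$. So $\ll N_{y,t}(\ell)$ of them meet $J$, which gives (c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lines}(ii)]
Let $\theta\in(0,1/2)$ be a small constant, to be chosen last. By Lebesgue's density theorem we may shrink $G$ to a compact subset of a bounded open interval $I$ with $\lambda(I\setminus G)\leq\theta\lambda(I)$. We use only blocks so large that the $L_2h_t$-neighborhood of $G$ lies in $I$.

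Attach to each $y\in G_t$ the data $\sigma,\rho,H$ of Lemma \ref{lem:holes}. For any $F\subseteq G_t$, Vitali's covering lemma selects points $y\in F$ whose intervals $y+h_t[-\rho,\rho]$ are disjoint and have total length $\gg\lambda^*(F)$, where $\lambda^*$ is outer measure. Let $H(F)$ be the union of the corresponding sets $y+h_tH$. Then
\begin{equation}\label{vitali}
\lambda(H(F))\gg\eps_t\lambda^*(F).
\end{equation}
Split $G_t$ into the set $F_t$ where $\sigma\geq\sigma_0$ and the set $F_t'$ where $\sigma<\sigma_0$, for a small constant $\sigma_0$.

We first show that $F_t'$ is small. A maximal $L_2h_t$-separated subset of $G_t$ has $\ll\lambda(I)/(L_2h_t)$ elements. Every point of $H(F_t')$ has the form $y+sh_t$, with $y$ in this subset and $|s|\leq2L_2$, and there is then $z\in\Delta_{y,t}$ with
\[
|z_1+sb(z)|\leq1,\qquad|z'|\leq3,\qquad L_1^{-2}\leq|b(z)|\leq2\sigma_0.
\]
For $L_1^{-2}\leq\tau\leq2\sigma_0$, those $z$ with $\tau/2<|b(z)|\leq\tau$ lie in the body
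\[
\{z:|z_1|\leq3\tau L_2,\ |z'|\leq3,\ |b(z)|\leq\tau\}.
\]
This body contains $L_1^{-2}\Pi(L_2)$, so by Lemma \ref{lem:good} and \textbf{(V)} it contains $\ll\eps_t\tau^2L_2$ lattice points. Each such $z$ accounts for an interval of values of $s$ of length at most $4/\tau$. Summing over dyadic $\tau$ and over $y$ gives $\lambda(H(F_t'))\ll\eps_t\sigma_0\lambda(I)$. By \eqref{vitali} we can fix $\sigma_0$, depending only on $m$ and $n$, so that $\lambda^*(F_t')\leq\lambda(I)/8$. The sum of $\lambda(G_t)$ over a block is at least $T\lambda(G)/2\geq T\lambda(I)/4$, so
\begin{equation}\label{many}
\sum_{T\leq t<2T}\lambda^*(F_t)\geq T\lambda(I)/8.
\end{equation}

Now consider $H(F_t)$. By Lemma \ref{lem:holes}(a) and \eqref{empty2}, its distance from $G$ is at least $h_t$. So it meets only those components $J$ of $I\setminus G$ with $\lambda(J)\geq h_t$. Each $J$ meets at most two of the selected intervals, since these are disjoint and centered in $G$. Lemma \ref{lem:holes}(c) and \eqref{spread} therefore give
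\[
\lambda(H(F_t))\ll\sum_{J:\,\lambda(J)\geq h_t}\lambda(J)\Big(\eps_t+\big(\log(2\lambda(J)/h_t)\big)^{-2}\Big).
\]
Sum this over finitely many blocks for which $S=\sum\eps_t\geq1$. For each $J$ the logarithmic terms have bounded sum, because $h_t=2^{-dt}$. Since $\eps_t$ is constant on each block, \eqref{vitali} and \eqref{many} yield
\[
S\lambda(I)\ll(S+1)\,\lambda(I\setminus G)\leq2S\theta\lambda(I).
\]
This is false when $\theta$ is small enough, and the theorem is proved.
\end{proof}

\end{document}
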